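\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathbf{m}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{The radiative collapse of the classical atom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two opposite extended charges coupled to the Maxwell field and start them on a large Kepler ellipse. We prove that they spiral into each other in the time predicted by Landau and Lifshitz, and that they stay together afterwards. The charges need not be small; only a discrete set of bare masses is excluded. The proof rests on a non-linear adiabatic theorem for $N$ charges without restriction on time, which we deduce from a dispersive estimate for slowly varying memory kernels.
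\end{abstract}

\maketitle

\section{Introduction and main result}

According to classical electrodynamics, an electron orbiting a nucleus radiates and therefore falls into the nucleus. This objection to Rutherford's atom is the starting point of Bohr's paper \cite{Bo}, and Landau and Lifshitz \cite[\S75]{LaLi} computed the time of the fall by averaging Larmor's formula over a Kepler orbit. We derive their prediction from the coupled equations for the charges and the field. To our knowledge, the existing rigorous results cover only a bounded number of revolutions, during which the orbit loses a vanishing fraction of its energy.

We work with Abraham's model of rigid extended charges; see \cite{Sp}. For $\alpha=1,\dots,N$, particle $\alpha$ has position $q_\alpha$, velocity $v_\alpha=\dot q_\alpha$, acceleration $a_\alpha=\dot v_\alpha$ and bare mass $m_\alpha>0$. Its charge density $\rho_\alpha\in C_c^\infty(\R^3)$ is real, radial and supported in $\{|x|\le R\}$, and $e_\alpha:=\int\rho_\alpha\neq0$. The equations are
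\begin{equation}\label{eq:ml}
\begin{cases}
\partial_tE=\curl B-\sum_\alpha\rho_\alpha(x-q_\alpha)v_\alpha\,,\qquad \partial_tB=-\curl E\,,\\[2pt]
\dive E=\sum_\alpha\rho_\alpha(x-q_\alpha)\,,\qquad \dive B=0\,,\\[2pt]
\dfrac{d}{dt}\dfrac{m_\alpha v_\alpha}{\sqrt{1-|v_\alpha|^2}}=\displaystyle\int\rho_\alpha(x-q_\alpha)\,(E+v_\alpha\times B)\,dx\,.
\end{cases}
\end{equation}
A charge in uniform motion with velocity $u$, $|u|<1$, carries the field
\begin{equation}\label{eq:soliton}
\hat E_{\alpha,u}(k)=-i\,\frac{k-(k\cdot u)u}{|k|^2-(k\cdot u)^2}\,\hat\rho_\alpha(k)\,,\qquad B_{\alpha,u}=u\times E_{\alpha,u}\,,
\end{equation}
where $\hat f(k)=\int e^{-ik\cdot x}f\,dx$. As in \cite{KuSp2,KuSp3}, we prescribe the initial positions and velocities and take
\begin{equation}\label{eq:initial}
(E,B)|_{t=0}=\sum_\alpha\big(E_{\alpha,v_\alpha(0)},B_{\alpha,v_\alpha(0)}\big)(x-q_\alpha(0))\,.
\end{equation}
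Problem \eqref{eq:ml}, \eqref{eq:initial} has a unique global solution with fields in $L^2$, and the energy $\sum_\alpha m_\alpha(1-|v_\alpha|^2)^{-1/2}+\frac12\|(E,B)\|_2^2$ is conserved \cite{KoSp,KuSp2,BaDeDu}. The electrostatic energy and the effective mass of a particle are
$$
U_\alpha:=\frac12\iint\frac{\rho_\alpha(x)\rho_\alpha(y)}{4\pi|x-y|}\,dx\,dy\,,\qquad M_\alpha:=m_\alpha+\tfrac43U_\alpha\,.
$$
Instead of a smallness condition we impose a non-resonance condition.

\begin{assumption}\label{ass:main}
For every $\alpha$ and every $\omega\in\R$,
\begin{equation}\label{eq:nonres}
m_\alpha+\frac23\iint\rho_\alpha(x)\rho_\alpha(y)\,\frac{e^{-i\omega|x-y|}}{4\pi|x-y|}\,dx\,dy\neq0\,.
\end{equation}
\end{assumption}

This excludes the undamped self-oscillations of a charge at rest found by Bohm and Weinstein \cite{BoWe}. The left side of \eqref{eq:nonres} equals $M_\alpha$ at $\omega=0$ and tends to $m_\alpha$ at infinity. Its imaginary part is $-\omega\hat\rho_\alpha(\omega)^2/(6\pi)$, where $\hat\rho_\alpha(\omega)$ is the value of $\hat\rho_\alpha$ on $\{|k|=|\omega|\}$, and this function has isolated zeros. Thus, \emph{for any $\rho_\alpha$, the excluded masses form a finite set or a sequence tending to zero}. The assumption holds for small charges, and it holds for all masses under the Wiener condition that $\hat\rho_\alpha$ has no real zeros.

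For our main result let $N=2$ and $e_1e_2<0$, and put
$$
g:=-\frac{e_1e_2}{4\pi}\,,\qquad \mu:=\frac{M_1M_2}{M_1+M_2}\,,\qquad \sigma:=\frac{e_1}{M_1}-\frac{e_2}{M_2}\,,\qquad \Gamma:=\frac{g\sigma^2}{6\pi}>0\,.
$$
We write $r=q_1-q_2$, $Q=(M_1q_1+M_2q_2)/(M_1+M_2)$ and $V=\dot Q$. The Kepler orbit through $(r,\dot r)$ has energy, angular momentum, semi-latus rectum and eccentricity given by
$$
H=\frac\mu2|\dot r|^2-\frac g{|r|}\,,\qquad J=\mu\, r\times\dot r\,,\qquad p=\frac{|J|^2}{\mu g}\,,\qquad \eta^2=1+\frac{2Hp}{g}\,.
$$
A subscript $t$ indicates the value at time $t$. The lifetime computed in \cite{LaLi} is $\mathcal T(p_0,\eta_0^2)$, where
\begin{equation}\label{eq:lifetime}
\mathcal T(p,\xi):=\frac{2p^3}{3\Gamma\sqrt{1-\xi}\,\big(1+\sqrt{1-\xi}\big)^2}\,,\qquad p>0\,,\ \xi<1\,.
\end{equation}

\begin{theorem}\label{main}
Let $N=2$, $e_1e_2<0$ and let Assumption \ref{ass:main} hold. For every $\bar\eta\in[0,1)$ there are $d,\bar p>0$ with the following property. If $V_0=0$, $\eta_0\le\bar\eta$ and $p_0\ge\bar p$, then for the solution of \eqref{eq:ml}, \eqref{eq:initial} the time $T:=\inf\{t\ge0:\ |r_t|\le d\}$ is finite, and
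$$
\left|\frac{T}{\mathcal T(p_0,\eta_0^2)}-1\right|\lesssim p_0^{-1/2}\,,\qquad \sup_{t\ge T}|r_t|\lesssim1\,.
$$
Moreover, for all $t\in[0,T]$ one has $\eta_t\le(1+\bar\eta)/2$ and
\begin{equation}\label{eq:mainfine}
\big|T-t-\mathcal T(p_t,\eta_t^2)\big|\lesssim p_t^{5/2},\quad
\Big|\eta_t^2-\eta_0^2\Big(\frac{p_t}{p_0}\Big)^{3/2}\Big|\lesssim p_t^{-1/2},\quad |V_t|\lesssim p_t^{-3/2}.
\end{equation}
All constants depend only on $\bar\eta$, the $\rho_\alpha$ and the $m_\alpha$.
\end{theorem}

The distance $d$ does not depend on $p_0$. The theorem therefore follows the atom through all of its revolutions, whose number is of order $p_0^{3/2}$, until its size is a fixed multiple of the size of the charges. The relative error $p_0^{-1/2}$ is of the order of the initial speed. By \eqref{eq:mainfine} the orbit becomes circular, and $|r_t|\sim(6\Gamma(T-t))^{1/3}$ for $1\ll T-t\ll p_0^3$. For a circular orbit with $e_2=-e_1$ and $M_2\gg M_1$, formula \eqref{eq:lifetime} reduces to the familiar $p_0^3/(4r_{\rm cl}^2)$ with $r_{\rm cl}=e_1^2/(4\pi M_1)$. We do not treat the resonant masses or the limit $\eta_0\to1$, and we do not claim that the error terms are optimal.

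Theorem \ref{main} is based on a result for any number of charges. It says that, after a few light crossing times, the field has adjusted to the particles and the motion takes place on the Kepler time scale only. This remains so for as long as the particles form a dilute cluster. Let
$$
\ell(t):=\min_{\alpha\ne\beta}|q_\alpha(t)-q_\beta(t)|\,.
$$

\begin{theorem}\label{adiabatic}
Let $N\ge2$, $\Lambda\ge1$, $v_*<1$ and let Assumption \ref{ass:main} hold. There is a $d_0$ with the following property. Consider a solution of \eqref{eq:ml}, \eqref{eq:initial} with $|v_\alpha(0)|\le v_*$ such that on some interval $[0,T]$, for all $\alpha,\beta$,
\begin{equation}\label{eq:cluster}
\ell\ge d_0\,,\qquad |q_\alpha-q_\beta|\le\Lambda\ell\,,\qquad |v_\alpha-v_\beta|\le\Lambda\ell^{-1/2}\,.
\end{equation}
\begin{enumerate}
\item[(a)] One has $|a_\alpha|\le C_0\ell^{-2}$ on $[0,T]$ and, for every $j\ge1$,
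$$
|\partial_t^ja_\alpha(t)|\le C_j\,\ell(t)^{-2-3j/2}\qquad\text{if}\quad C_j\ell(0)\le t\le T\,.
$$
\item[(b)] For every $\nu$ there are functions $\mathcal A^\nu_\alpha(q,v)$, smooth away from collisions, polynomial in $v$ and determined by the $\rho_\beta$ and $m_\beta$, such that, if in addition all $|v_\beta|\le\Lambda\ell^{-1/2}$ on $[0,T]$,
$$
|a_\alpha(t)-\mathcal A_\alpha^\nu(q(t),v(t))|\le C_\nu'\,\ell(t)^{-\nu}\qquad\text{if}\quad C'_\nu\ell(0)\le t\le T\,.
$$
\end{enumerate}
The constants $C_j$ and $C_\nu'$ are independent of $T$ and of the solution.
\end{theorem}

The $\mathcal A^\nu_\alpha$ are obtained by expanding in the retardation and eliminating higher derivatives. Thus (b) shows that the formal post-Coulombian expansion is asymptotic to all orders.

Theorem \ref{adiabatic} is a non-linear adiabatic theorem for a field without a spectral gap. We take our strategy from the work of Frank and Gang \cite{FrGa} on the Landau--Pekar equations, which builds on \cite{GaGr} and on the stability theory of solitons \cite{BuPe}. They derive adiabatic behavior from dispersion. A non-resonance condition gives integrable decay for the linear problem with frozen coefficients. This decay survives a slow variation of the coefficients, and a bootstrap with weighted control functions then handles the non-linearity.

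In our setting the linear problem describes the response of one charge to its own field. It is a Volterra equation, and the counterpart of the adiabatic dispersive estimate in \cite{FrGa} reads as follows.

\begin{assumption}\label{ass:disp}
Let $L>0$ and let $\mathcal U\subset\R^3$ be compact. For $u\in\mathcal U$ let $\m_u$ be an invertible $3\times3$ matrix and let $K_u\in C^2([0,L],\R^{3\times3})$ satisfy $K_u(0)=K_u(L)=0$. Both are Lipschitz in $u$, and
$$
\mathcal D_u(z):=\m_u+\int_0^Le^{-zs}K_u(s)\,ds
$$
is invertible for all $u\in\mathcal U$ and $\re z\ge0$.
\end{assumption}

\begin{theorem}\label{dispersive}
Under Assumption \ref{ass:disp} there are $\kappa,\delta>0$ with the following property. Let $u:[t_0,t_1]\to\mathcal U$ have Lipschitz constant at most $\delta$ and let $K$ be continuous with $|K(t,s)-K_{u(t)}(s)|\le\delta$. If $b$ is bounded and measurable on $[t_0-L,t_1]$ and
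$$
\m_{u(t)}b(t)+\int_0^LK(t,s)\,b(t-s)\,ds=f(t)\qquad\text{for}\ t\in[t_0,t_1]\,,
$$
then for these $t$, with a constant independent of the interval,
$$
|b(t)|\lesssim e^{-\kappa(t-t_0)}\sup_{[t_0-L,t_0)}|b|+\sup_{t_0\le s\le t}e^{-\kappa(t-s)}|f(s)|\,.
$$
\end{theorem}

In Theorem \ref{main} only kernels with small $u$ occur. Theorem \ref{adiabatic}(a), where the common velocity of the cluster is unrestricted, uses the general case.

\smallskip

We end this introduction with a comparison with earlier work. The closest results are due to Kunze and Spohn, who derived from \eqref{eq:ml} the Darwin correction \cite{KuSp2} and the dipole radiation damping \cite{KuSp3}; see also \cite{KuSp1} for one charge in an external field. They assume that the charges are small, so that the memory term is a perturbation of the bare mass. For initial distances of order $\ell$ they consider times of order $\ell^{3/2}$. We follow them in first bounding derivatives of the acceleration and then expanding the force. What is new is that the charges are not small, that all orders are covered, and above all that we reach the times of order $\ell^3$ on which radiation changes the orbit, while the size of the system shrinks by an unbounded factor.

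For one charge in an external potential, Komech and Spohn \cite{KoSp} proved under the Wiener condition that the acceleration tends to zero; this does not give a time scale for large orbits. The linearization at a uniformly moving charge is analyzed in \cite{ImKoSp}, for a neutral particle and again under the Wiener condition. Finally, collapse should not be taken for granted: Eliezer \cite{El} showed that a point electron which obeys the Lorentz--Dirac equation and moves radially towards an attracting Coulomb center never reaches it.


\section{Dispersive estimates with time-dependent kernels}

In this section we prove Theorem \ref{dispersive}. We make no use of \eqref{eq:ml}.

\subsection{Preparations for the proof}

We begin with constant coefficients and extend $K_u$ by zero to $s>L$.

\begin{lemma}\label{frozen}
There are $\kappa>0$ and matrix functions $G_u$ with $|G_u(t)|\lesssim e^{-2\kappa t}$, uniformly in $u\in\mathcal U$, such that for bounded $b$ the equation $\m_ub(t)+\int_0^tK_u(s)b(t-s)\,ds=h(t)$ on $[0,t_1]$ implies
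\begin{equation}\label{eq:duhamel}
b(t)=\m_u^{-1}h(t)+\int_0^tG_u(t-s)h(s)\,ds\,.
\end{equation}
\end{lemma}

\begin{proof}
Two integrations by parts give $|\mathcal D_u(z)-\m_u|\lesssim(1+|z|)^{-2}$ for $\re z\ge-1$. By compactness there is a $\kappa\in(0,1/2)$ such that $\mathcal D_u(z)^{-1}$ exists and is uniformly bounded for $\re z\ge-2\kappa$. In this half-plane $\mathcal D_u(z)^{-1}-\m_u^{-1}$ is analytic and $O((1+|z|)^{-2})$. It is therefore the Laplace transform of
$$
G_u(t)=\frac1{2\pi i}\int_{\re z=-2\kappa}e^{zt}\big(\mathcal D_u(z)^{-1}-\m_u^{-1}\big)\,dz\,,
$$
which has the stated decay. The identity $\mathcal D_u^{-1}\mathcal D_u=1$ becomes $\m_u^{-1}K_u+G_u\m_u+G_u*K_u=0$, and this yields \eqref{eq:duhamel}.
\end{proof}

\subsection{Proof of Theorem \ref{dispersive}}

We may take $t_0=0$. Consider the non-decreasing functions
$$
\mathcal M(t):=\sup_{-L\le s\le t}e^{\kappa s}|b(s)|\,,\qquad \mathcal F(t):=\sup_{[-L,0)}|b|+\sup_{0\le s\le t}e^{\kappa s}|f(s)|\,.
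$$
We fix $t$ and freeze the coefficients at $u=u(t)$. On $[0,t]$ the equation in Lemma \ref{frozen} holds with
\begin{align*}
h(s)&=f(s)+(\m_u-\m_{u(s)})b(s)+\int_0^L\big(K_u(s')-K(s,s')\big)b(s-s')\,ds'\\
&\quad-\int_s^\infty K_u(s')b(s-s')\,ds'\,.
\end{align*}
The last term involves $b$ only at negative times and vanishes for $s\ge L$. Since $|u-u(s)|\le\delta(t-s)$, we get
$$
|h(s)|\lesssim e^{-\kappa s}\big(\mathcal F(t)+\delta(1+t-s)\mathcal M(t)\big)\,.
$$
By \eqref{eq:duhamel},
$$
e^{\kappa t}|b(t)|\lesssim\big(\mathcal F(t)+\delta\mathcal M(t)\big)\Big(1+\int_0^\infty(1+s)e^{-\kappa s}\,ds\Big)\,.
$$
Hence $\mathcal M\lesssim\mathcal F+\delta\mathcal M$. For small $\delta$ this gives $\mathcal M\lesssim\mathcal F$, which is the assertion. \qed


\section{The reference dynamics}\label{sec:kepler}

Here we recall the averaging calculation of \cite[\S75]{LaLi} in the form in which we need it. On the set of all $(r,\dot r)$ with $\eta<1$, the flow of $\mu\ddot r=-gr/|r|^3$ is periodic, with a smooth period, and
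\begin{equation}\label{eq:ellipse}
\frac p2\le|r|\le\frac p{1-\eta}\,,\qquad |\dot r|^2\le\frac{2g}{\mu|r|}\,.
\end{equation}
We say that a function on this set has degree $\nu$ if it is multiplied by $\lambda^\nu$ under $(r,\dot r)\mapsto(\lambda r,\lambda^{-1/2}\dot r)$. The period has degree $3/2$. For $\eta_1<1$ the set $\{\eta\le\eta_1,\ p=1\}$ is compact, so a continuous function of degree $\nu$ is $O(p^\nu)$ on $\{\eta\le\eta_1\}$.

The rates of change of $p$ and $\eta^2$ due to radiation will turn out to be
$$
f_1:=-\frac{2\Gamma p}{|r|^3}\,,\qquad f_2:=2\Gamma\Big(\frac{1-\eta^2}{|r|^3}-\frac p{|r|^4}\Big)\,.
$$
The reference dynamics is the system $\dot p=\bar f_1$, $\dot\xi=\bar f_2$ with
$$
\bar f_1(p,\xi):=-\frac{2\Gamma(1-\xi)^{3/2}}{p^2}\,,\qquad \bar f_2(p,\xi):=-\frac{3\Gamma\xi(1-\xi)^{3/2}}{p^3}\,.
$$

\begin{lemma}\label{reference}
There are smooth functions $\chi_1$ and $\chi_2$ on $\{\eta<1\}$, of degrees $-1/2$ and $-3/2$, such that the derivative of $\chi_i$ along the Kepler flow is $f_i-\bar f_i(p,\eta^2)$. Moreover,
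\begin{equation}\label{eq:clock}
\bar f_1\,\partial_p\mathcal T+\bar f_2\,\partial_\xi\mathcal T=-1\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau$ be the period and $\vartheta$ the true anomaly. Then $p/|r|=1+\eta\cos\vartheta$ and $dt/\tau=(1-\eta^2)^{3/2}p^{-2}|r|^2\,d\vartheta/(2\pi)$. The time averages of $|r|^{-3}$ and $|r|^{-4}$ are thus $(1-\eta^2)^{3/2}p^{-3}$ and $(1-\eta^2)^{3/2}(1+\eta^2/2)p^{-4}$, so $\bar f_i(p,\eta^2)$ is the average of $f_i$. If $\Theta_t$ denotes the Kepler flow, an integration by parts shows that
$$
\chi_i:=\frac1\tau\int_0^\tau t\,(f_i-\bar f_i)\circ\Theta_t\,dt
$$
has the required derivative. Its degree exceeds that of $f_i$ by $3/2$. Finally, with $y=\sqrt{1-\xi}$, the left side of \eqref{eq:clock} equals $-(4y^2+(1-y)(1+3y))/(1+y)^2=-1$.
\end{proof}


\section{Decomposition of the Lorentz force}

We now eliminate the field from \eqref{eq:ml}. Let $|v_\alpha(0)|\le v_*$. The initial energy is then bounded independently of the positions. Consequently, for some $\bar v\in[v_*,1)$ and all $t\ge0$,
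\begin{equation}\label{eq:crude}
|v_\alpha(t)|\le\bar v\,,\qquad |\partial_t^ja_\alpha(t)|\lesssim_j1\quad(j\ge0)\,.
\end{equation}
For the second bound note that all space derivatives of $\rho_\alpha*E$ and $\rho_\alpha*B$ are controlled by the energy. One differentiates the last equation in \eqref{eq:ml} repeatedly and uses the first two to remove time derivatives of the fields.

We continue the trajectories to $t<0$ by uniform motion. By \eqref{eq:initial}, the field is then the retarded field of these trajectories. Put $W_{\alpha\beta}:=\rho_\alpha*\rho_\beta$. The force on particle $\alpha$ is $\sum_\beta F_{\alpha\beta}$, where $F_{\alpha\beta}=-\nabla\phi-\partial_tA+v_\alpha\times\curl A$ at $x=q_\alpha(t)$ and
\begin{equation}\label{eq:potentials}
(\phi,A)(t,x)=\int W_{\alpha\beta}\big(x-y-q_\beta(t-|y|)\big)\,\big(1,v_\beta(t-|y|)\big)\,\frac{dy}{4\pi|y|}\,.
\end{equation}

\subsection{The self-force}

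In this subsection we drop the index $\alpha=\beta$. Let $dn$ be the normalized measure on $\mathbb S^2$, let $L:=2R/(1-\bar v)$, and let $w$ be the smooth odd function on $\R$ with $w(|x|)=|x|W(x)$. It vanishes outside $(-2R,2R)$. We set
\begin{align*}
c(n,v,v')&:=\frac{(1-n\cdot v)v'-(1-v\cdot v')n}{1-n\cdot v'}\,,\\
\mathsf K(s,y,v,v')&:=\int_{\mathbb S^2}w(s-n\cdot y)\,\partial_{v'}c(n,v,v')\,dn\,.
\end{align*}
The matrix $\mathsf K$ is smooth. The substitution $n\mapsto-n$ shows that it is even in $(y,v,v')$.

\begin{lemma}\label{self}
With $K(t,s):=\mathsf K(s,q(t)-q(t-s),v(t),v(t-s))$,
$$
F_{\alpha\alpha}(t)=-\int_0^LK(t,s)\,a(t-s)\,ds\,.
$$
\end{lemma}

\begin{proof}
We have $s\int W(x-sn)\,dn=\int w(s-n\cdot x)\,dn$, since both sides solve the wave equation in $(s,x)$ with Cauchy data $(0,W)$. Therefore
$$
(\phi,A)(t,x)=\int_{-\infty}^t\int_{\mathbb S^2}w\big(t-t'-n\cdot(x-q(t'))\big)\,(1,v(t'))\,dn\,dt'\,.
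$$
Differentiation in $t$ produces no boundary term because $w$ is odd. Write $v=v(t)$, $v'=v(t-s)$ and $\theta(s)=s-n\cdot(q(t)-q(t-s))$. Since $\theta'(s)=1-n\cdot v'$, we obtain
\begin{align*}
F_{\alpha\alpha}&=-\int_{\mathbb S^2}\int_0^\infty w'(\theta)\big((1-n\cdot v)v'-(1-v\cdot v')n\big)\,ds\,dn\\
&=-\int_{\mathbb S^2}\int_0^\infty(w\circ\theta)'(s)\,c(n,v,v')\,ds\,dn\,.
\end{align*}
The function $w\circ\theta$ vanishes for $s=0$ and for $s\ge L$. An integration by parts finishes the proof.
\end{proof}

Let $\m_u$ be the derivative of $u\mapsto mu/\sqrt{1-|u|^2}$, which is positive definite, and let $K_u(s):=\mathsf K(s,su,u,u)$. Differentiating $c$ we find
\begin{equation}\label{eq:ku}
\begin{split}
K_u(s)&=\int_{\mathbb S^2}w\big((1-n\cdot u)s\big)\,S_u(n)\,dn\,,\\
S_u(n)&=1+\frac{u\otimes n+n\otimes u}{1-n\cdot u}-\frac{(1-|u|^2)\,n\otimes n}{(1-n\cdot u)^2}\,.
\end{split}
\end{equation}
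In particular $K_0=\frac23w$. We also note that
\begin{equation}\label{eq:moments}
\int_0^\infty w\,ds=2U\,,\qquad \int_0^\infty s\,w\,ds=\frac{e^2}{4\pi}\,.
\end{equation}

\begin{lemma}\label{symbol}
Under Assumption \ref{ass:main}, these $\m_u$ and $K_u$ satisfy Assumption \ref{ass:disp} with $\mathcal U=\{|u|\le\bar v\}$.
\end{lemma}

\begin{proof}
Only the invertibility of $\mathcal D_u(z)$ needs an argument. For $0\ne\zeta\in\C^3$,
$$
\bar\zeta\cdot S_u(n)\zeta=\Big|n\times\Big(\zeta+\frac{n\cdot\zeta}{1-n\cdot u}\,u\Big)\Big|^2\,.
$$
This vanishes only if $\zeta$ is a multiple of $n-u$, so it is positive for all but at most two $n$. By \eqref{eq:ku},
\begin{equation}\label{eq:form}
\bar\zeta\cdot\mathcal D_u(z)\zeta=\bar\zeta\cdot\m_u\zeta+\int_{\mathbb S^2}\tilde w\Big(\frac z{1-n\cdot u}\Big)\frac{\bar\zeta\cdot S_u(n)\zeta}{1-n\cdot u}\,dn\,,
\end{equation}
where
$$
\tilde w(z):=\int W(x)\frac{e^{-z|x|}}{4\pi|x|}\,dx=\frac1{(2\pi)^3}\int\frac{\hat\rho(k)^2}{|k|^2+z^2}\,dk\,,
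$$
the last formula being valid for $\re z>0$ and for $z=0$. Hence \eqref{eq:form} is positive for real $z\ge0$, and it has non-zero imaginary part if $\re z>0$ and $\im z\neq0$.

It remains to consider $z=i\omega$ with $\omega\in\R\setminus\{0\}$, where $\im\tilde w(i\omega)=-\omega\hat\rho(\omega)^2/(4\pi)$. If $u\neq0$, then $\hat\rho(\omega/(1-n\cdot u))\ne0$ for almost every $n$, and again \eqref{eq:form} has non-zero imaginary part. If $u=0$, then $\mathcal D_0(i\omega)$ is multiplication by the left side of \eqref{eq:nonres}.
\end{proof}

\subsection{The mutual forces}

Let $\alpha\ne\beta$ and $|q_\alpha(t)-q_\beta(t)|\ge4R$. For $|y|\le2R$ define the retarded time $t_*$ and the vectors $X$ and $n$ by
$$
X=q_\alpha(t)-y-q_\beta(t_*)\,,\qquad t-t_*=|X|\,,\qquad n=X/|X|\,.
$$
Then
\begin{equation}\label{eq:ret}
\frac14\le\frac{|X|}{|q_\alpha(t)-q_\beta(t)|}\le\frac2{1-\bar v}\,,\qquad \frac{dt_*}{dt}=\frac{1-n\cdot v_\alpha(t)}{1-n\cdot v_\beta(t_*)}\,.
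\end{equation}
According to the Li\'enard--Wiechert formula \cite[\S63]{LaLi}, a unit point charge with retarded velocity $v'$ and acceleration $a'$ has the fields
$$
E=\frac1{4\pi(1-n\cdot v')^3}\Big(\frac{(1-|v'|^2)(n-v')}{|X|^2}+\frac{n\times((n-v')\times a')}{|X|}\Big)\,,\qquad B=n\times E\,.
$$
Thus
\begin{equation}\label{eq:mutual}
F_{\alpha\beta}(t)=\int W_{\alpha\beta}(y)\big(\Phi_2+\Phi_1\,a_\beta(t_*)\big)\,dy\,,\qquad \Phi_i=\Phi_i(X,v_\alpha(t),v_\beta(t_*))\,,
\end{equation}
where $\Phi_i$ is smooth for $X\ne0$ and homogeneous of degree $-i$ in $X$, and $\Phi_2(X,0,0)=X/(4\pi|X|^3)$. The equation of motion of particle $\alpha$ has become
\begin{equation}\label{eq:delay}
\m_{\alpha,v_\alpha(t)}\,a_\alpha(t)+\int_0^LK_\alpha(t,s)\,a_\alpha(t-s)\,ds=\sum_{\beta\ne\alpha}F_{\alpha\beta}(t)\,.
\end{equation}
Since $|K_\alpha(t,s)-K_{\alpha,v_\alpha(t)}(s)|\lesssim\sup_{[t-L,t]}|a_\alpha|$, Theorem \ref{dispersive} applies to the operator on the left side whenever the acceleration is small.


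\section{Bounds on the accelerations}

In this section we prove part (a) of Theorem \ref{adiabatic}. We take $d_0\ge\max\{1,4R,L\}$, and implied constants do not depend on $d_0$. We write $|a|=\max_\alpha|a_\alpha|$.

\subsection{Preparations for the proof}

The size of the cluster hardly changes during a light crossing time.

\begin{lemma}\label{window}
Let $C\ge1$ and $t\in[0,T]$, and let $\ell(t)$ be sufficiently large depending on $C$ and $\Lambda$. Then $\frac12\le\ell(t')/\ell(t)\le2$ for all $t'\ge0$ in $[t-C\ell(t),t]$. Moreover, for every $C'\geq 0$ there is a $C''$ such that $t\ge C''\ell(0)$ implies $t-C\ell(t)\ge C'\ell(0)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cluster}, $\ell^{3/2}$ has Lipschitz constant at most $3\Lambda/2$, which gives the first claim. Suppose $t-C\ell(t)<C'\ell(0)$ and let $t'=\max\{0,t-C\ell(t)\}$. Since $|\dot\ell|\le2$, we have $\ell(t)\le2\ell(t')\le2(1+2C')\ell(0)$. Hence $t<(C'+2C(1+2C'))\ell(0)$.
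\end{proof}

We choose $d_0$ so large that the lemma applies with $C=2\Lambda/(1-\bar v)$. By \eqref{eq:ret}, the corresponding interval contains all times which enter \eqref{eq:delay}.

\subsection{Bound on $a$}

We use the continuous control function
$$
\mathcal M_0(t):=\sup_{0\le s\le t}\ell(s)^2|a(s)|\,.
$$
Since $a=0$ for negative times, \eqref{eq:mutual} and \eqref{eq:delay} give $\mathcal M_0(0)\lesssim1$. Suppose that $\mathcal M_0(t)\le d_0$. Then $|a|\le\ell^{-1}\le d_0^{-1}$ on $[0,t]$, so by \eqref{eq:mutual} and Lemma \ref{window} the right side of \eqref{eq:delay} is $O(\ell^{-2})$ there. For large $d_0$, Theorem \ref{dispersive} yields for $t'\le t$
$$
|a(t')|\lesssim\sup_{0\le s\le t'}e^{-\kappa(t'-s)}\ell(s)^{-2}\lesssim\ell(t')^{-2}\,,
$$
where we used $\ell(t')\le(1+2(t'-s))\ell(s)$. Thus $\mathcal M_0(t)\le d_0$ implies $\mathcal M_0(t)\lesssim1$. For large $d_0$ we conclude by continuity that $\mathcal M_0(T)\lesssim1$. This fixes $d_0$.

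\subsection{Bounds on the derivatives of $a$}

Let $j\ge1$ and assume the bounds of order less than $j$. Fix $t$, and let $\ell$ stand for the number $\ell(t)$. In view of \eqref{eq:crude} we may assume that $\ell$ is large depending on $j$. Put $C=2+4\Lambda/(1-\bar v)$ and $I=[t-(2j+2)C\ell,t]$. By Lemma \ref{window}, if $t\ge C_j\ell(0)$ with $C_j$ large, then $I\subset(0,T]$, we have $\ell/2\le\ell(t')\le2\ell$ on $I$, and the bounds of lower order hold on $I$.

For $t'\in I$ we introduce the slow time $\tau=\ell^{-3/2}t'$. The induction hypothesis says that the $\tau$-derivatives of orders $0,\dots,j-1$ of $\ell^2a_\alpha$ are $O(1)$. Equivalently, those of orders $1,\dots,j$ of $\ell^{1/2}v_\alpha$ are $O(1)$.

Consider times $t'$ for which \eqref{eq:delay} involves only times in $I$. Since $q_\alpha(t')-q_\alpha(t'-s)=\int_0^sv_\alpha(t'-s')\,ds'$, the first $j$ derivatives in $\tau$ of $\m_{\alpha,v_\alpha(t')}$ and $K_\alpha(t',s)$ are $O(1)$. For the mutual forces put $\Upsilon=\ell^{1/2}(v_\alpha(t')-v_\beta(t_*))$. This is $O(1)$ by \eqref{eq:cluster} and the bound on $a$. From \eqref{eq:ret} we get
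$$
\frac d{d\tau}\frac X\ell=\Upsilon+\frac{n\cdot\Upsilon}{1-n\cdot v_\beta(t_*)}\,v_\beta(t_*)\,,\qquad
\frac d{d\tau}\frac{t_*}{\ell^{3/2}}=\frac{1-n\cdot v_\alpha(t')}{1-n\cdot v_\beta(t_*)}\,.
$$
Differentiating these identities repeatedly shows that the $\tau$-derivatives of orders $1,\dots,j$ of $X/\ell$, $\ell^{-3/2}t_*$, $\ell^{1/2}v_\beta(t_*)$ and $\Upsilon$ are $O(1)$. So the first $j$ derivatives in $\tau$ of $\ell^2\Phi_2$ and $\ell\,\Phi_1$ are $O(1)$ as well.

We apply $\ell^2\partial_\tau^j$ to \eqref{eq:delay} and set $b_\alpha:=\ell^2\partial_\tau^ja_\alpha=\ell^{2+3j/2}\partial_t^ja_\alpha$. Every term which does not contain $b$ is $O(1)$, and therefore
$$
\Big|\m_{\alpha,v_\alpha(t')}b_\alpha(t')+\int_0^LK_\alpha(t',s)\,b_\alpha(t'-s)\,ds\Big|\lesssim1+\ell^{-1}\sup_{[t'-(C-2)\ell,\,t']}|b|\,.
$$
Theorem \ref{dispersive} on $[t'-\ell,t']$ now gives, whenever $[t'-C\ell,t']\subset I$,
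$$
|b(t')|\lesssim1+\big(\ell^{-1}+e^{-\kappa\ell}\big)\sup_{[t'-C\ell,\,t']}|b|\,.
$$
We iterate this $2j+2$ times, starting from $t'=t$, and then use $|b|\lesssim\ell^{2+3j/2}$ from \eqref{eq:crude}. The result is $|b(t)|\lesssim1$, which proves Theorem \ref{adiabatic}(a). \qed


\section{Effective equations}\label{sec:eff}

Throughout this section we work under the hypotheses of Theorem \ref{adiabatic}(b) and write $\ell=\ell(t)$. Each estimate is asserted for $C\ell(0)\le t\le T$, with $C$ depending on the number of derivatives involved. By part (a) and Lemma \ref{window},
\begin{equation}\label{eq:slow}
|\partial_t^iq_\alpha|\lesssim_i\ell^{1-3i/2}\qquad(i\ge1)
\end{equation}
at time $t$ and at all earlier times which enter \eqref{eq:delay}. The expansions below are classical; see \cite{Da}, \cite[\S\S65, 75]{LaLi} and \cite{Sp}. Our task is to control the remainders.

\subsection{Expansion of the forces}

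Abraham's Lagrangian
$$
\mathcal L_\alpha(u):=m_\alpha\big(1-\sqrt{1-|u|^2}\big)+U_\alpha\Big(1-\int_{\mathbb S^2}\frac{1-|u|^2}{1-n\cdot u}\,dn\Big)
$$
is smooth and radial, and $\mathcal L_\alpha(u)=\frac12M_\alpha|u|^2+O(|u|^4)$.

\begin{lemma}\label{selfexp}
The left side of \eqref{eq:delay} equals
$$
\frac d{dt}\nabla\mathcal L_\alpha(v_\alpha)-\frac{e_\alpha^2}{6\pi}\,\dot a_\alpha+O(\ell^{-9/2})\,.
$$
\end{lemma}

\begin{proof}
We drop $\alpha$. Since $\mathsf K$ is even in $(y,v,v')$, its gradient in these variables is $O(\ell^{-1/2})$ at the relevant points. Hence $K(t,s)=K_{v(t)}(s)+O(\ell^{-5/2})$ and $K_{v(t)}=\frac23w+O(\ell^{-1})$. Moreover, $a(t-s)=a(t)-s\dot a(t)+O(\ell^{-5})$. By \eqref{eq:moments}, the left side of \eqref{eq:delay} is thus $\mathcal D_{v}(0)a-e^2\dot a/(6\pi)+O(\ell^{-9/2})$. The Hessian of $u\mapsto(1-|u|^2)/(1-n\cdot u)$ is $-2S_u(n)/(1-n\cdot u)$. By \eqref{eq:ku} and \eqref{eq:moments}, $\mathcal D_u(0)$ is therefore the Hessian of $\mathcal L_\alpha$.
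\end{proof}

For $\alpha\ne\beta$ and $j\ge0$ let $h_j:=W_{\alpha\beta}*|x|^{j-1}/(4\pi)$ and
$$
(\phi_j,A_j)(t,x):=\frac{(-\partial_t)^j}{j!}\Big[h_j(x-q_\beta(t))\,\big(1,v_\beta(t)\big)\Big]\,.
$$

\begin{lemma}\label{mutualexp}
The Lorentz forces of $\phi_j$ and $A_j$ on particle $\alpha$ are $O(\ell^{-2-j/2})$ and $O(\ell^{-3-j/2})$, respectively. For every $j_0$, the Lorentz force of $\sum_{j<j_0}(\phi_j,A_j)$ differs from $F_{\alpha\beta}$ by $O(\ell^{-2-j_0/2})$.
\end{lemma}

\begin{proof}
For $\lambda\in[0,1]$ let $(\phi^\lambda,A^\lambda)$ be given by \eqref{eq:potentials} with $t-\lambda|y|$ in place of $t-|y|$. On the integrand $\partial_\lambda$ acts as $-|y|\partial_t$. We substitute $z=x-y-q_\beta(t-\lambda|y|)$ and obtain
$$
\partial_\lambda^j(\phi^\lambda,A^\lambda)=(-\partial_t)^j\int W_{\alpha\beta}(z)\,\frac{|X|^{j-1}\,(1,v_\beta(t_*))}{4\pi(1-\lambda n\cdot v_\beta(t_*))}\,dz\,,
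$$
where now $X=x-z-q_\beta(t_*)$, $t-t_*=\lambda|X|$ and $n=X/|X|$. At $\lambda=0$ this is $j!\,(\phi_j,A_j)$.

For $x$ near $q_\alpha(t)$ the length $|X|$ is comparable to $\ell$, and
$$
\partial_tt_*=\frac1{1-\lambda n\cdot v_\beta(t_*)}\,,\qquad \nabla_xt_*=-\lambda n\,\partial_tt_*\,.
$$
Together with \eqref{eq:slow}, this shows inductively that $X/\ell$ and $\ell^{1/2}v_\beta(t_*)$ have bounded derivatives of each order with respect to $\ell^{-3/2}t$ and $x/\ell$, uniformly in $\lambda$. Thus $\partial_\lambda^j\phi^\lambda=O(\ell^{-1-j/2})$ and $\partial_\lambda^jA^\lambda=O(\ell^{-3/2-j/2})$. A further derivative gains $\ell^{-1}$ if it is in $x$ and $\ell^{-3/2}$ if it is in $t$. The lemma follows from Taylor's formula in $\lambda$.
\end{proof}

For $\varrho<|x|$, the mean of $|\cdot|^{j-1}$ over the sphere of radius $\varrho$ around $x$ is
$$
\frac{(|x|+\varrho)^{j+1}-(|x|-\varrho)^{j+1}}{2(j+1)|x|\varrho}\,.
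$$
So for $|x|>2R$ the function $h_j$ is a finite linear combination of $|x|^{j-1},|x|^{j-3},\dots$. Its leading term is $e_\alpha e_\beta|x|^{j-1}/(4\pi)$, and for $j=0,1$ there is no other term.

\subsection{Proof of Theorem \ref{adiabatic}(b)}

By a monomial we mean a product of components of derivatives $\partial_t^iq_\beta$, $i\ge1$, with a coefficient $h(q)$ which is translation invariant, homogeneous and smooth away from collisions. Its weight is $-\deg h$ plus the sum of $3i/2-1$ over the factors. By \eqref{eq:cluster} and \eqref{eq:slow}, a monomial of weight $\nu$ is $O(\ell^{-\nu})$. Its time derivative is a sum of monomials of weight $\nu+3/2$.

On the left side of \eqref{eq:delay} we expand $\m$ and $\mathsf K$ around $y=v=v'=0$ and the trajectory around $t$. The only term of weight $2$ is $M_\alpha a_\alpha$. On the right side we use Lemma \ref{mutualexp}. For every half-integer $\nu\ge5/2$ we obtain
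\begin{equation}\label{eq:formal}
M_\alpha a_\alpha=\sum_{\beta\ne\alpha}\frac{e_\alpha e_\beta}{4\pi}\frac{q_\alpha-q_\beta}{|q_\alpha-q_\beta|^3}+\mathcal S_\alpha^\nu+O(\ell^{-\nu})\,,
\end{equation}
where $\mathcal S^\nu_\alpha$ collects the finitely many monomials of weights in $[5/2,\nu)$ of a series which does not depend on the solution.

The $i$-th derivative of the error in \eqref{eq:formal} is $O(\ell^{-\nu-3i/2})$. Indeed, for $\nu'\geq\nu$ the error is $O(\ell^{-\nu'})$ on $[t-1,t]$, and its derivative of order $2i$ is $O(1)$ there. By interpolation its $i$-th derivative is $O(\ell^{-\nu'/2})$. We take $\nu'=2\nu+3i$ and differentiate $\mathcal S^{\nu'}_\alpha-\mathcal S^\nu_\alpha$ term by term.

We now construct, by induction on $\nu$, sums $\mathcal A^\nu_\alpha$ of monomials of weights at least $2$, involving only $q$ and $v$, such that
$$
\partial_t^i(a_\alpha-\mathcal A_\alpha^\nu)=O(\ell^{-\nu-3i/2})\qquad\text{for all}\ i\ge0\,.
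$$
For $\nu=5/2$ the Coulomb term in \eqref{eq:formal}, divided by $M_\alpha$, will do. Given $\mathcal A^\nu$, the chain rule expresses every $\partial_t^iq_\beta$ with $i\ge2$ through monomials in $q$ and $v$ of weights at least $3i/2-1$. The error and its derivatives are smaller than the corresponding bounds \eqref{eq:slow} by a factor $\ell^{2-\nu}$. We insert these expressions into $\mathcal S_\alpha^{\nu+1/2}$, whose weights are at least $5/2$. Then \eqref{eq:formal} provides $\mathcal A^{\nu+1/2}_\alpha$. \qed

\subsection{The equations for two charges}

Let $N=2$, let $D:=e_1q_1+e_2q_2$ be the dipole moment, and consider the Darwin Lagrangian
$$
\mathcal L:=\mathcal L_1(v_1)+\mathcal L_2(v_2)+\frac g{|r|}\Big(1-\frac{v_1\cdot v_2}2-\frac{(r\cdot v_1)(r\cdot v_2)}{2|r|^2}\Big)\,.
$$

\begin{proposition}\label{darwin}
One has
\begin{equation}\label{eq:darwin}
\frac d{dt}\frac{\partial\mathcal L}{\partial v_\alpha}-\frac{\partial\mathcal L}{\partial q_\alpha}=\frac{e_\alpha}{6\pi}\dddot D+\mathcal R_\alpha\,,\qquad|\mathcal R_\alpha|\lesssim\ell^{-4}\,,
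\end{equation}
and there is a function $\Pi=O(\ell^{-5/2})$ such that $\mathcal R_1+\mathcal R_2=\dot\Pi+O(\ell^{-9/2})$.
\end{proposition}

The last assertion will control the recoil of the atom over times of order $\ell^3$.

\begin{proof}
We apply Lemmas \ref{selfexp} and \ref{mutualexp}. Up to $O(\ell^{-9/2})$, only $\phi_0,\dots,\phi_4$ and $A_0,A_1,A_2$ contribute to $F_{\alpha\beta}$. We replace each $h_j$ by its leading term $-g|x|^{j-1}$, which changes the force by $O(\ell^{-5})$.

The gauge transformation generated by $\frac12\partial_t[h_2(x-q_\beta)]$ turns $(\phi_0+\phi_2,A_0)$ into
$$
-\frac g{|x-q_\beta|}\Big(1,\ \frac{v_\beta+(n\cdot v_\beta)n}2\Big)\,,\qquad n=\frac{x-q_\beta}{|x-q_\beta|}\,.
$$
Its Lorentz force is the Euler--Lagrange expression of the interaction term in $\mathcal L$.

Next, $\phi_1=0$ and $A_1=ga_\beta$, while $\nabla\phi_3=-\frac13g\dot a_\beta$. Together they give the force $-\frac23g\dot a_\beta=e_\alpha e_\beta\dot a_\beta/(6\pi)$. With the corresponding term in Lemma \ref{selfexp} this adds up to $e_\alpha\dddot D/(6\pi)$.

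There remains the force $-\nabla\phi_4+\nabla(v_\alpha\cdot A_2)-\frac d{dt}A_2(t,q_\alpha(t))$, which is $O(\ell^{-4})$. Its last term is the derivative of a quantity of size $O(\ell^{-5/2})$. To sum the first two terms over $\alpha$, we give particle $\alpha$ its own time $t_\alpha$ and write $\partial_\alpha=\partial/\partial t_\alpha$. Since $\nabla h_j$ is odd, the sum is the value at $t_1=t_2=t$ of
$$
\frac{\partial_1^4-\partial_2^4}{24}\,\nabla h_4(q_1-q_2)-\frac{\partial_1^2-\partial_2^2}2\,\big[(v_1\cdot v_2)\nabla h_2(q_1-q_2)\big]\,.
$$
Both differential operators contain the factor $\partial_1+\partial_2$, which is $d/dt$ on the diagonal. What is left after removing this factor is $O(\ell^{-5/2})$ by \eqref{eq:slow}.
\end{proof}


\section{Bounds on the orbit}

We now prove Theorem \ref{main}. Here $\ell=|r|$. Put $\eta_1=(1+\bar\eta)/2$, and let $T^*$ be the supremum of all $t$ such that on $[0,t]$
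\begin{equation}\label{eq:boot}
\ell>d\,,\qquad\eta<\eta_1\,,\qquad|V|<\ell^{-5/4}\,.
\end{equation}
We will choose first $d$ and then $\bar p$ large. Until $d$ is fixed, implied constants do not depend on it. By \eqref{eq:ellipse}, $\ell$ and $p$ are comparable on $[0,T^*)$, and $|v_\alpha|\lesssim\ell^{-1/2}$ there. So for $d\ge d_0$ both parts of Theorem \ref{adiabatic} apply, with $v_*=1/2$ and $\Lambda$ independent of $d$. In particular, Proposition \ref{darwin} holds on $[t_1,T^*)$ with $t_1:=C\ell(0)$ and a suitable constant $C$.

\subsection{The initial layer}

\begin{lemma}\label{layer}
If $p_0$ is sufficiently large, then $T^*>t_1$ and, for $0\le t\le t_1$,
$$
|p_t/p_0-1|+|\eta_t^2-\eta_0^2|\lesssim p_0^{-1/2}\,,\qquad|V_t|\lesssim p_0^{-3/2}\,.
$$
\end{lemma}

\begin{proof}
Let $t\le\min\{t_1,T^*\}$, so that $t\lesssim p_0$. Since $\ell^{3/2}$ is Lipschitz, $\ell$ is comparable to $p_0$ on $[0,t]$, and $|a|\lesssim p_0^{-2}$ there. Hence $r$ and $\dot r$ have changed by $O(p_0^{1/2})$ and $O(p_0^{-1})$. This gives the first bound.

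All velocities up to time $t$ are $O(p_0^{-1/2})$, so in \eqref{eq:mutual} we have $X=\pm r+O(p_0^{1/2})$. Thus \eqref{eq:delay} implies
$$
m_\alpha a_\alpha(t)+\frac23\int_0^Lw_\alpha(s)\,a_\alpha(t-s)\,ds=(-1)^\alpha\frac{gr}{|r|^3}+O(p_0^{-5/2})\,.
$$
By \eqref{eq:moments}, the integral of the left side over $[0,t]$ is $M_\alpha(v_\alpha(t)-v_\alpha(0))+O(p_0^{-2})$. In the sum over $\alpha$ the Coulomb terms cancel, and we get the second bound. For large $p_0$ the two bounds show that \eqref{eq:boot} holds at $\min\{t_1,T^*\}$. Hence $T^*>t_1$.
\end{proof}

\subsection{Balance laws}

We abbreviate $\theta:=\ell^{-1/2}+\ell|V|$. By \eqref{eq:boot}, $\theta\le2d^{-1/4}$.

\begin{proposition}\label{balance}
On $[t_1,T^*)$ there are $C^1$ functions
$$
P=(M_1+M_2)V+O(\ell^{-3/2})\,,\qquad\hat p=p+O(1)\,,\qquad\hat\xi=\eta^2+O(\ell^{-1})
$$
such that
\begin{equation}\label{eq:averaged}
\frac{dP}{dt}=O(\ell^{-9/2}),\quad\frac{d\hat p}{dt}=\bar f_1(\hat p,\hat\xi)+O(\theta\ell^{-2}),\quad\frac{d\hat\xi}{dt}=\bar f_2(\hat p,\hat\xi)+O(\theta\ell^{-3}).
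\end{equation}
\end{proposition}

\begin{proof}
From \eqref{eq:darwin} and \eqref{eq:slow} we get $M_\alpha a_\alpha=(-1)^\alpha gr/|r|^3+O(\ell^{-3})$, and so
\begin{equation}\label{eq:newton}
\mu\ddot r=-\frac{gr}{|r|^3}+O(\ell^{-3})\,,\qquad\ddot D=-\frac{\sigma gr}{|r|^3}+O(\ell^{-3})\,.
\end{equation}
Let $\pi_\alpha:=\partial\mathcal L/\partial v_\alpha=M_\alpha v_\alpha+O(\ell^{-3/2})$. We modify the Noether charges of $\mathcal L$ as follows:
\begin{align*}
P&:=\pi_1+\pi_2-\frac{e_1+e_2}{6\pi}\ddot D-\Pi\,,\\
\tilde H&:=\sum_\alpha v_\alpha\cdot\pi_\alpha-\mathcal L-\frac{\dot D\cdot\ddot D}{6\pi}=H+O(\ell^{-2})\,,\\
\tilde J&:=\sum_\alpha(q_\alpha-Q)\times\pi_\alpha-\frac{\sigma\mu}{6\pi}\,r\times\ddot D=J+O(\ell^{-1/2})\,.
\end{align*}
In the second line we used the bound on $V$ in \eqref{eq:boot}. The Lagrangian $\mathcal L$ is autonomous and invariant under translations and rotations, and $\sum_\alpha e_\alpha(q_\alpha-Q)=\sigma\mu r$. Therefore Proposition \ref{darwin} yields the claims about $P$ and, together with \eqref{eq:newton},
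\begin{align*}
\frac{d\tilde H}{dt}&=-\frac{|\ddot D|^2}{6\pi}+\sum_\alpha v_\alpha\cdot\mathcal R_\alpha=-\frac{\Gamma g}{|r|^4}+O(\ell^{-9/2})\,,\\
\frac{d\tilde J}{dt}&=-\frac{\sigma\mu}{6\pi}\,\dot r\times\ddot D-V\times(\pi_1+\pi_2)+\sum_\alpha(q_\alpha-Q)\times\mathcal R_\alpha=-\frac{\Gamma J}{|r|^3}+O(\theta\ell^{-5/2})\,.
\end{align*}
Thus $\tilde p:=|\tilde J|^2/(\mu g)=p+O(1)$ and $\tilde\xi:=1+2\tilde H\tilde p/g=\eta^2+O(\ell^{-1})$ satisfy
$$
\frac{d\tilde p}{dt}=f_1+O(\theta\ell^{-2})\,,\qquad\frac{d\tilde\xi}{dt}=f_2+O(\theta\ell^{-3})
$$
with $f_1$ and $f_2$ from Section \ref{sec:kepler}.

We set $\hat p:=\tilde p-\chi_1(r,\dot r)$ and $\hat\xi:=\tilde\xi-\chi_2(r,\dot r)$. The gradients of $\chi_1$ and $\chi_2$ in $\dot r$ have degrees $0$ and $-1$. By Lemma \ref{reference} and \eqref{eq:newton},
$$
\frac d{dt}\chi_i(r,\dot r)=f_i-\bar f_i(p,\eta^2)+O(\ell^{-2-i})\,,\qquad i=1,2\,.
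$$
For large $d$, replacing $(p,\eta^2)$ by $(\hat p,\hat\xi)$ in $\bar f_i$ causes an error of the same size. This proves \eqref{eq:averaged}.
\end{proof}

\subsection{Proof of Theorem \ref{main}. First part: the fall}

For large $d$, the quantity $-d\hat p/dt$ is comparable to $\hat p^{-2}$ on $[t_1,T^*)$ by \eqref{eq:averaged}. Since $\hat p>0$, it follows that $T^*<\infty$. Moreover, we can use $\hat p$ as a variable of integration and find
\begin{equation}\label{eq:integrals}
\int_{t_1}^t\ell^{-9/2}\,dt'\lesssim\hat p_t^{-3/2}\,,\qquad\int_t^{T^*}\ell^{-1/2}\,dt'\lesssim\hat p_t^{5/2}\,.
\end{equation}
The first bound, the equation for $P$ and Lemma \ref{layer} give $|V_t|\lesssim p_t^{-3/2}$. In particular, $\theta\lesssim\ell^{-1/2}$.

Next we divide the last two equations in \eqref{eq:averaged}. This yields $d\hat\xi/d\hat p=3\hat\xi/(2\hat p)+O(\hat p^{-3/2})$, that is, $d(\hat p^{-3/2}\hat\xi)/d\hat p=O(\hat p^{-3})$. By integration,
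$$
\hat\xi_t=\hat\xi_{t_1}\big(\hat p_t/\hat p_{t_1}\big)^{3/2}+O(\hat p_t^{-1/2})\,.
$$
Since $\hat p_t\le\hat p_{t_1}$, this and Lemma \ref{layer} imply the second bound in \eqref{eq:mainfine} on $[0,T^*]$, as well as $\eta_t^2\le\bar\eta^2+O(d^{-1/2})$. For large $d$ the last two inequalities in \eqref{eq:boot} are therefore still strict at $T^*$. So $\ell(T^*)=d$, which means that $T=T^*$.

Finally, \eqref{eq:clock} and \eqref{eq:averaged} give $\frac d{dt}\mathcal T(\hat p,\hat\xi)=-1+O(\ell^{-1/2})$. We integrate from $t\ge t_1$ to $T$ and use \eqref{eq:integrals} to obtain
$$
T-t=\mathcal T(\hat p_t,\hat\xi_t)+O(d^3)+O(p_t^{5/2})=\mathcal T(p_t,\eta_t^2)+O(d^{1/2}p_t^{5/2})\,.
$$
By Lemma \ref{layer}, the outer equality extends to $t\le t_1$. Once $d$ is fixed, this is the first bound in \eqref{eq:mainfine}, and the case $t=0$ is the formula for the lifetime.

\subsection{Proof of Theorem \ref{main}. Second part: the charges stay together}

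The conserved energy is of no direct use here, because it includes the radiation emitted during the fall. We remove this radiation by changing the past of the trajectories.

Let $t_0:=T-2d/(1-\bar v)$, which is positive for large $p_0$. On $[t_0,T]$ the distance $\ell$ is comparable to $d$ by Lemma \ref{window}. Let $(E^\sharp,B^\sharp)$ be the retarded field of the trajectories which agree with $q_\alpha$ on $[t_0,\infty)$ and move uniformly with velocity $v_\alpha(t_0)$ before. Denote by $F_\alpha$ and $F_\alpha^\sharp$ the Lorentz forces of $(E,B)$ and $(E^\sharp,B^\sharp)$ on particle $\alpha$, and put
$$
\mathcal E^\sharp:=\sum_\alpha\Big(\frac{m_\alpha}{\sqrt{1-|v_\alpha|^2}}-m_\alpha-U_\alpha\Big)+\frac12\|(E^\sharp,B^\sharp)\|_2^2\,.
$$
By Maxwell's equations, $d\mathcal E^\sharp/dt=\sum_\alpha v_\alpha\cdot(F_\alpha-F_\alpha^\sharp)$ for $t\ge t_0$.

For all $\alpha,\beta$, the function $t-t'-|q_\alpha(t)-q_\beta(t')|$ increases with $t$ and decreases with $t'$. At $(t,t')=(T,t_0)$ it is at least $d>2R$. The same holds for the modified trajectories. By \eqref{eq:potentials}, times $t'\le t_0$ do not contribute to either force at times $t\ge T$. Hence $F_\alpha=F_\alpha^\sharp$ on $[T,\infty)$. On $[t_0,T]$ both forces are $O(d^{-2})$, by Lemma \ref{self}, \eqref{eq:mutual} and the bound on $a$, and the velocities are $O(d^{-1/2})$. Thus
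$$
\mathcal E^\sharp(t)=\mathcal E^\sharp(t_0)+O(d^{-3/2})\qquad\text{for all}\ t\ge T\,.
$$

At time $t_0$ the field $(E^\sharp,B^\sharp)$ is a sum of two translates of fields \eqref{eq:soliton}. The difference $E_{\alpha,u}-E_{\alpha,0}$ is $O(|u|^2)$ in $L^2$. It is divergence free, hence orthogonal to both Coulomb fields. Moreover, $\|B_{\alpha,u}\|_2^2=\frac43U_\alpha|u|^2+O(|u|^4)$. Since $|B_{\alpha,u}(x)|\lesssim|u|(1+|x|)^{-2}$, the magnetic cross term is $O(|v_1||v_2|/d)$. Altogether, at time $t_0$,
$$
\mathcal E^\sharp=\sum_\alpha\frac{M_\alpha}2|v_\alpha|^2-\frac g{|r|}+O(d^{-2})=-\frac{g(1-\eta^2)}{2p}+O(d^{-2})\,.
$$
So there is a $c>0$ such that, for large $d$, we have $\mathcal E^\sharp(t)\le-c/d$ for all $t\ge T$. We now fix $d$.

On the other hand, $\|E^\sharp\|_2$ is at least the norm of the gradient part of $E^\sharp$, which is the Coulomb field of the two charges. By Newton's theorem, $\mathcal E^\sharp(t)\ge-g/|r_t|$ whenever $|r_t|\ge2R$. Therefore $|r_t|\le\max\{2R,gd/c\}$ for all $t\ge T$, and Theorem \ref{main} is proved. \qed


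\end{document}
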